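\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{df}[teo]{Definition}
\newtheorem{ex}[teo]{Example}
\newtheorem{oss}[teo]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Gal}{\mathrm{Gal}(\bar{\Q}/\Q)}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\wh}{\widehat}

\title[Faithful Galois action on a single manifold]{The absolute Galois group acts faithfully on deformation classes of projective structures on a single manifold}
\author{Claude}
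\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We exhibit one simply connected closed manifold $M$ of real dimension $10$ such that $\Gal$ acts faithfully on a set of deformation classes of projective varieties diffeomorphic to $M$. Every number field of degree at least three over its maximal totally real subfield is the field of moduli of such a class. The varieties are rational and are built from flat $SL_2$-bundles on closed $3$-manifolds. They are distinguished by a new deformation invariant, which equals the absolute value of the hyperbolic volume of the flat bundle.
\end{abstract}

\maketitle

\section*{Introduction}

An automorphism $\sigma$ of $\C$ turns a smooth projective variety $X$ into another one, $X^\sigma$, and Serre \cite{serre} discovered that the two need not be homeomorphic. Write $X\sim X'$ if $X$ and $X'$ are \emph{deformation equivalent}, that is, joined by a chain of smooth projective families over connected bases of finite type. Conjugation respects this relation, and every class has a member defined over $\bar\Q$. So $\Gal$ permutes the deformation classes.

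Bauer, Catanese and Grunewald \cite{bcg} proved that this action is faithful, using surfaces of general type. Easton and Vakil \cite{ev} obtained the analogous result for irreducible components of moduli, and Gonz\'alez-Diez and Jaikin-Zapirain \cite{gj} showed that Beauville surfaces suffice. In all these constructions the topology becomes more complicated as the number field grows. For surfaces this cannot be avoided, because a smooth $4$-manifold carries only finitely many deformation classes of projective structures \cite{fm}.

We prove that in dimension five a single manifold is enough. Let $X_0$ be obtained from $\PP^3\times\PP^1\times\PP^1$ by blowing up, one after the other, the strict transforms of the four subvarieties
$$\{x_j=0\}\times\text{diagonal},\qquad j=0,1,2,3 .$$
Let $M$ be the smooth manifold underlying $X_0$. It is simply connected, has $b_2=7$, and is diffeomorphic to a toric variety.

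\begin{teo}\label{A}
Let $K\subset\C$ be a number field of degree at least $3$ over its maximal totally real subfield. There is a smooth projective rational fivefold $X$ over $K$ with the following properties.
\begin{enumerate}
\item All conjugates $X^\sigma$ are diffeomorphic to $M$. For a suitable polarization of $X$ they are all symplectomorphic.
\item $X^\sigma\sim X$ if and only if $\sigma$ is the identity on $K$.
\end{enumerate}
In particular, $\Gal$ acts faithfully on a set of deformation classes of projective structures on $M$.
\end{teo}

Conjugation does not in general preserve the differentiable type. The set meant in the last sentence consists of those classes all of whose conjugates live on $M$.

The theorem follows from a link with three-dimensional topology. Let $T$ be a closed connected oriented $3$-manifold and $\rho\colon\pi_1(T)\to SL_2(\C)$ a representation. Pull back the volume form of hyperbolic space by a smooth $\rho$-equivariant map from the universal cover of $T$. Its integral over $T$ is the \emph{volume} $\vol(T,\rho)$. For the holonomy of a hyperbolic metric this is the Riemannian volume.

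\begin{teo}\label{B}
Let $k\subset\C$ be a field. To every $T$ and every $\rho\colon\pi_1(T)\to SL_2(k)$ one can attach, after auxiliary choices, a smooth projective rational fivefold $X(T,\rho)$ over $k$, diffeomorphic to $M$, such that:
\begin{enumerate}
\item the conjugate of $X(T,\rho)$ by $\tau\in\operatorname{Aut}(\C)$ is a variety $X(T,\tau\rho)$;
\item if $X(T,\rho)\sim X(T',\rho')$, then $|\vol(T,\rho)|=|\vol(T',\rho')|$.
\end{enumerate}
\end{teo}

The construction uses neither Belyi's theorem nor Mn\"ev universality. A triangulation of $T$ gives a configuration of lines in $\PP^3$. We hide this configuration in two vector bundles of rank two which are very unstable but topologically trivial, and the four blow-ups record an isomorphism of these bundles along the coordinate tetrahedron. The main difficulty is that a degeneration of such a fivefold need not come from bundles at all. We therefore recover the volume intrinsically, from the mixed Hodge structure on $H^7$ of the universal torsor. A gap in its weights makes this number constant in every smooth projective family.

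Several ideas are borrowed. Lines in a simplex represent classes in $K_3$ in the work of Bloch \cite{bloch} and Gerdes \cite{gerdes}. Volumes appear as periods of mixed Tate motives in Goncharov's paper \cite{gon}, and the rigidity of such periods goes back to Beilinson \cite{beil}. Carlson, Clemens and Morgan \cite{ccm} detected Abel--Jacobi invariants in the mixed Hodge structure on the homotopy of a blow-up. Kapovich and Koll\'ar \cite{kk} built varieties from $3$-manifolds for a different purpose. Our bundles come from the constructions of Ferrand and Serre \cite{ferrand,hart}.

Manifolds with infinitely many deformation classes of projective structures were known before \cite{ruan,st}. The basic examples are the products of $\PP^1$ with Dolgachev surfaces, whose classes are all fixed by $\Gal$. For conjugate varieties that do differ topologically, see \cite{charles,ms,schr,sz}.

We do not know whether dimension three or four is possible, nor whether one manifold suffices among varieties of general type. Two concrete cases of the theorems are given in the last section.

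Cohomology has rational coefficients unless indicated otherwise, and $\PP(E)$ is the bundle of lines in $E$.

\section{Rational fivefolds from bundles on a double space}\label{s1}

Put $f=x_0x_1x_2x_3$, $H_j=\{x_j=0\}$ and $A=\{f=0\}\subset\PP^3$. Let $\pi\colon W\to\PP^3$ be the double cover $w^2=f^2$. It consists of two copies $W_\pm=\{w=\pm f\}$ of $\PP^3$, glued along $A$. Throughout, $\E$ denotes an algebraic vector bundle of rank two on $W$ with trivial determinant. It restricts to bundles $E_\pm$ on $\PP^3$, together with an isomorphism $\varphi\colon E_+|_A\to E_-|_A$.

\begin{df}
Let $\Gamma_j\subset\PP(E_+)\times_{\PP^3}\PP(E_-)$ be the graph of $\varphi$ over $H_j$. The fivefold $X(\E)$ is obtained by blowing up $\Gamma_0$ and then, in order, the strict transforms of $\Gamma_1,\Gamma_2,\Gamma_3$.
\end{df}

Thus $X_0=X(\OO^2)$. The group $H^2(X(\E),\Z)$ has a basis consisting of the hyperplane class $h$ of $\PP^3$, the classes $\alpha,\beta$ of $\OO(1)$ on $\PP(E_+)$ and $\PP(E_-)$, and the exceptional classes $d_0,\dots,d_3$. We have
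$$c_1=4h+2\alpha+2\beta-\textstyle\sum_j d_j .$$

We need a second description. On $B=\PP(E_+)$ let $\ell\subset E_+$ be the tautological line and $Q=E_+/\ell$. Along $\{f=0\}\subset B$, the map $\varphi^{-1}$ induces a surjection $q\colon E_-\to Q$. For $0\le j\le4$ let $F_j\subset E_-$ be the sheaf of sections on $B$ whose image under $q$ vanishes along $x_0\cdots x_{j-1}=0$; so $F_0=E_-$. If $(t_1,t_2)$ is a local frame of $E_-$ with $q(t_1)=0$, then $(t_1,\,x_0\cdots x_{j-1}t_2)$ is a frame of $F_j$. In these frames the inclusion $F_{j+1}\to F_j$ is $\diag(1,x_j)$, and multiplication by $x_j$, as a map $F_j(-1)\to F_{j+1}$, is $\diag(x_j,1)$.

\begin{lem}\label{chain}
$X(\E)$ is the smooth subvariety of $\PP(F_0)\times_B\dots\times_B\PP(F_4)$ formed by the $(\ell_0,\dots,\ell_4)$ such that $F_{j+1}\to F_j$ maps $\ell_{j+1}$ into $\ell_j$ for all $j$.
\end{lem}

\begin{proof}
With $\ell_j=(b_j:a_j)$, the conditions read $a_jb_{j+1}=x_jb_ja_{j+1}$, and $\Gamma_j=\{a_0=x_j=0\}$. Suppose that the variety of tuples $(\ell_0,\dots,\ell_j)$ is the result of the first $j$ blow-ups. In it, $\{a_j=0\}$ is a local section over $B$, and it is the strict transform of $\{a_0=0\}$. Hence the strict transform of $\Gamma_j$ is the smooth subvariety $\{a_j=x_j=0\}$. The next equation describes its blow-up.
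\end{proof}

Let $\wh X(\E)\to X(\E)$ be the $(\C^*)^7$-bundle of nonzero vectors
$$x\in\OO(-1)\subset\C^4,\qquad u\in\ell,\qquad v_j\in\ell_j\quad(0\le j\le 4).$$
The two maps above send $v_{j+1}$ to $y_jv_j$ and $x\otimes v_j$ to $e_jv_{j+1}$, for regular functions $y_j,e_j$ on $\wh X(\E)$ with
$$x_j=y_je_j .$$
The equation $e_j=0$ defines the $j$-th exceptional divisor. On it we have $x_j=0$ and $\ell_0=\varphi(\ell)$. In particular the seven line bundles $\OO(-1),\ell,\ell_0,\dots,\ell_4$ form a basis of the Picard group, so that $\wh X(\E)$ is the universal torsor.

\begin{prop}\label{diffeo}
Assume that $\E$ is topologically trivial. Then suitable smooth trivializations of $E_\pm$, which agree along $A$, induce a diffeomorphism $X(\E)\to X_0$. It lifts to an equivariant diffeomorphism of universal torsors compatible with $x,u,v_0$ and the $e_j$.

If $\lambda$ is an ample class on $X_0$ and $N\gg0$, then $\lambda+Nh$ is ample on both varieties, and they are symplectomorphic for K\"ahler forms in this class.
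\end{prop}

\begin{proof}
A continuous section of $\E$ agrees, on any given fibre of $\pi$, with a local holomorphic section of $\pi_*\E$. Using a partition of unity on $\PP^3$, we can therefore approximate it uniformly by smooth sections of the vector bundle $\pi_*\E$. Applying this to a continuous frame gives smooth trivializations of $E_+$ and $E_-$.

Locally on $\PP^3$ choose holomorphic frames of $E_\pm$ in which $\varphi=1$. Our trivializations are then smooth invertible matrices $g_\pm(x)$ such that $g_--g_+$ is $f$ times a smooth matrix. The matrix $g_+$ identifies $B$ with $\PP^3\times\PP^1$. Take frames $(t_1,t_2)$ with $t_1$ spanning $\ell$ on the source and $g_+\ell$ on the target. In these frames $g_+$ is upper triangular, so the lower left entry of $g_-$ is divisible by $f$. Hence $g_-$ remains smooth and invertible in the frames of the $F_j$. It gives a smooth isomorphism from the chain $F_\bullet$ to the corresponding chain for $\OO^2$. Lemma \ref{chain} now yields the first assertion.

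The resulting diffeomorphism of the ambient towers of $\PP^1$-bundles commutes with the projections to $\PP^3$ and is holomorphic on their fibres. Thus $\lambda$ is relatively ample on $X(\E)$, and some class $\lambda+N_0h$ contains K\"ahler forms $\omega_0$ on $X_0$ and $\omega_1$ on $X(\E)$. Transport $\omega_1$ to $X_0$, and let $p\colon X_0\to\PP^3$ be the projection. Both forms tame the complex structure of $X_0$ on $\ker dp$. By compactness, the forms $(1-s)\omega_0+s\omega_1+N_1p^*\omega_{FS}$, for $0\le s\le1$, tame it everywhere when $N_1\gg0$. They are cohomologous, so Moser's theorem applies.
\end{proof}

\begin{lem}\label{toric}
$X_0$ is diffeomorphic to a smooth projective toric variety, and its universal torsor is identified equivariantly with $(\C^2\setminus0)\times U_\Sigma$. Here $U_\Sigma\subset\C^{10}$ is the set of $(z_0,\dots,z_9)$ whose vanishing coordinates form a face of a simplicial complex $\Sigma$. The minimal non-faces of $\Sigma$ are the pairs $\{i,j\}$ with $j-i\ge5$ and some sets of four elements. Moreover $e_j=z_{5+j}$, and $e=(e_0,\dots,e_3)\colon U_\Sigma\to\C^4\setminus0$ has a section.
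\end{lem}

\begin{proof}
A smooth splitting $\C^2=\ell\oplus Q$ over $\PP^1$ identifies the chain $F_\bullet$ with the algebraic chain $\ell\oplus Q(-j)$, with maps $\diag(1,x_j)$. Since $Q\cong\ell^\vee$, the vectors $x$ and $u$ frame these bundles, and we may write $v_j=(b_j,a_j)\in\C^2$. The defining relations become
$$b_{j+1}=y_jb_j,\qquad a_j=e_ja_{j+1},\qquad x_j=y_je_j .$$
So $u$ and $z=(b_0,y_0,\dots,y_3,e_0,\dots,e_3,a_4)$ are coordinates on the torsor, and the torus acts diagonally on them. They are subject only to $u\neq0$ and
$$(z_0\cdots z_j,\ z_{j+5}\cdots z_9)\ne0\quad(0\le j\le4),\qquad (z_1z_5,z_2z_6,z_3z_7,z_4z_8)\ne0 .$$
This describes $\Sigma$. A section of $e$ is obtained by setting the other coordinates equal to $1$.
\end{proof}

By the Danilov--Jurkiewicz theorem, $H^*(X_0)$ is generated by $H^2$. The coordinates $z_i$ have the classes $\beta-\alpha$, $h-d_j$, $d_j$ and $\alpha+\beta-\sum d_j$. Hence the quadratic relations are spanned by
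\begin{equation}\label{quad}
\alpha^2,\quad\beta^2,\quad(\beta-\alpha)d_j,\quad(h-d_i)d_j\ \ (i<j),\quad(h-d_i)\bigl(\alpha+\beta-\textstyle\sum_jd_j\bigr).
\end{equation}

\begin{lem}\label{aut}
An automorphism $g$ of the graded ring $H^*(X_0,\Z)$ which fixes $c_1$ fixes $h$ and all $d_j$, and either fixes or exchanges $\alpha$ and $\beta$.
\end{lem}

\begin{proof}
The common zeros in $H_2(X_0,\R)$ of the quadrics \eqref{quad} form five lines. They are spanned by the primitive vectors $p_0,\dots,p_4$ on which $\alpha=\beta=0$, $h=1$, and $(d_0,\dots,d_3)$ equals respectively
$$(0,0,0,0),\quad(1,-1,0,0),\quad(1,1,-2,0),\quad(1,1,1,-3),\quad(1,1,1,1).$$
The class $c_1$ takes the value $4$ on the first four and $0$ on $p_4$. So $g$ permutes $p_0,\dots,p_3$ and sends $p_4$ to $\pm p_4$. Among the first four, only $p_1,p_2$ are congruent modulo $2$, and only $p_2,p_3$ are congruent modulo $3$. Also $p_4\equiv p_3\not\equiv-p_4$ modulo $4$. Hence all five are fixed. Therefore $g$ preserves $P=\langle\alpha,\beta\rangle$ and is the identity on $H^2/P$.

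Write $gh=h+\mu$ and $gd_j=d_j+\mu_j$ with $\mu,\mu_j\in P$. The equation $(h+\mu)^4=0$ holds in $H^*(\PP^3\times\PP^1\times\PP^1)$ and gives $\mu=0$. For $j\ge1$, apply $g$ to $(h-d_0)d_j=0$ and push forward to $\PP^3\times\PP^1\times\PP^1$. We find $(h-\mu_0)\mu_j=0$, so $\mu_j=0$. The same relation then gives $\mu_0d_1=0$.

Since $\alpha d_1\ne0$, the classes in $P$ that kill $d_1$ are the multiples of $\beta-\alpha$. Thus $\mu_0$ is such a multiple, and $g(\beta-\alpha)=\pm(\beta-\alpha)$. The primitive classes of square zero in $P$ are $\pm\alpha$ and $\pm\beta$, so also $g(\alpha+\beta)=\pm(\alpha+\beta)$. Finally $gc_1=c_1$ says that $\mu_0=2(g-1)(\alpha+\beta)$. Both sides must vanish, and the lemma follows.
\end{proof}

\section{A rigid invariant of the universal torsor}\label{s2}

We refer to \cite{deligne,ps} for mixed Hodge theory. Let $V$ be a rational mixed Hodge structure whose only types are $(p,p)$ and $(p+2,p+2)$. Each $\theta\in\Gr^W_{2p+4}V$ has a unique lift $\tilde\theta\in F^{p+2}V_\C$. We put
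$$\delta_V(\theta)=\operatorname{Im}\tilde\theta\ \in\ W_{2p}V_\R .$$
The linear map $\delta_V$ commutes with morphisms of such structures, including morphisms that shift both types by the same amount.

A \emph{marked variety} is a smooth projective $X$ with $h^{2,0}=0$, together with an isomorphism of graded rings $H^*(X_0,\Z)\cong H^*(X,\Z)$. Then $\operatorname{Pic}X=H^2(X,\Z)$, so the seven classes used in Section \ref{s1} define a $(\C^*)^7$-bundle $\wh X\to X$. If $\E$ is topologically trivial, Proposition \ref{diffeo} marks $X(\E)$. This marking preserves the classes $h,\alpha,\beta,d_j$.

The Leray spectral sequence of $\wh X\to X$ is a spectral sequence of mixed Hodge structures. Its second page is the Koszul complex $H^*(X)\otimes\Lambda^*H^2(X)$, in which $H^{2a}\otimes\Lambda^i$ has degree $2a+i$ and type $(a+i,a+i)$. The differentials after $d_2$ vanish for weight reasons. In each degree the weight filtration is thus a renumbering of the Leray filtration, and $\Gr^WH^*(\wh X)$ is the homology algebra of the Koszul complex. The marking identifies this algebra with the one for $X_0$. The identification is compatible with equivariant homeomorphisms of torsors.

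\begin{lem}\label{gap}
For a marked variety $X$, the mixed Hodge structure
$$V(X)=H^7(\wh X)\big/\bigl(H^3(\wh X)\cdot H^4(\wh X)\bigr)$$
has only the types $(4,4)$ and $(6,6)$. Its graded pieces are $G_8=\Gr^W_8H^7(\wh X_0)$ and $G_{12}=\Gr^W_{12}H^7(\wh X_0)$.
\end{lem}

\begin{proof}
We may compute the Koszul homology in the toric model of Lemma \ref{toric}. Its cohomology ring is the quotient of the Stanley--Reisner ring by a regular sequence of linear forms. So the Koszul homology is that of the Stanley--Reisner ring, and Hochster's formula \cite[Chapters 3 and 4]{bp} gives
$$\Gr^W_{2p}H^m(U_\Sigma)=\bigoplus_{|J|=p}\tilde H^{m-p-1}(\Sigma_J),$$
where $\Sigma_J$ is the full subcomplex on $J\subset\{0,\dots,9\}$.

The complex $\Sigma$ has the same $2$-skeleton as the complex $\Sigma'$ of all subsets of diameter at most $4$. The link of the least vertex of $\Sigma'_J$ is empty or a simplex. By induction, the components of $\Sigma'_J$ are contractible. Hence $\tilde H^1(\Sigma_J)=0$ for all $J$. Moreover, for $i\geq 0$, $\tilde H^i(\Sigma_J)\ne0$ requires $|J|\ge i+2$.

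It follows that $H^1(U_\Sigma)=H^2(U_\Sigma)=0$, that $H^m(U_\Sigma)$ is pure of weight $2m-2$ for $3\le m\le6$, and that $H^7(U_\Sigma)$ has only the weights $8$ and $12$. Now take the product with $\C^2\setminus0$. We see that $H^3(\wh X)$ and $H^4(\wh X)$ are pure of weights $4$ and $6$, that $H^7(\wh X)$ has weights $8,10,12$, and that its piece of weight $10$ is $H^3(\C^2\setminus0)\otimes H^4(U_\Sigma)$. So $H^3\cdot H^4$ is a pure substructure of weight $10$ which maps onto $\Gr^W_{10}H^7$.
\end{proof}

We obtain a linear map $\delta_X=\delta_{V(X)}\colon G_{12}\to G_8\otimes\R$ between spaces that do not depend on $X$.

\begin{prop}\label{rigid}
The map $\delta_X$ is constant in every smooth projective family of marked varieties, the marking being carried along by parallel transport.
\end{prop}

\begin{proof}
It suffices to treat a family over a smooth connected curve. All of $H^2$ is algebraic on every fibre. So after a finite base change the seven line bundles exist on the total space. The torsors $\wh X_t$ are then the complements of a relative normal crossing divisor in a smooth projective family of $(\PP^1)^7$-bundles. Hence the $V(X_t)$ form a variation of mixed Hodge structure.

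By Lemma \ref{gap} we have $F^5=F^6$, so Griffiths transversality says that $F^6$ is a flat subbundle. The lift to $F^6$ of a flat section of $\Gr^W_{12}$ is therefore flat, and so is its imaginary part.
\end{proof}

We now compute one value of $\delta_{X(\E)}$. Put $\wh\PP=\C^4\setminus0$ and let $\wh A\subset\wh\PP$ be the cone over $A$. Let $\kappa\in H^3(\wh\PP,\wh A)$ be the pull-back of the generator of $H^3(\Delta^3,\partial\Delta^3)$ under the map $x\mapsto(|x_j|/\sum_i|x_i|)_j$ to the standard simplex. This class comes from the combinatorics of the coordinate strata, and has weight $0$. The complement of $\wh A$ in the unit sphere is the product of an open simplex with $(S^1)^4$. Hence $H^m(\wh\PP,\wh A)$ vanishes for $m<3$ and equals $\Q\kappa$ for $m=3$. For the same reason, if $\Omega$ is the standard generator of $H^4((\C^*)^4)$, then
\begin{equation}\label{top}
\kappa\cup\Omega\in H^7(\wh\PP,\wh A)\ \text{ maps to a generator of }H^7(\wh\PP).
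\end{equation}

Let $\E$ be topologically trivial. Let $S$ be the variety of triples $(x,u,v)$, with $x\in\wh\PP$ and with $u,v$ nonzero vectors in the fibres of $E_+,E_-$ over $x$. Let $S_\Gamma\subset S$ be given by $x\in\wh A$ and $v\in\C^*\varphi(u)$. Since $S\simeq S^7\times S^3\times S^3$, the group $H^3(S)$ has a basis $\eta_+,\eta_-$ of type $(2,2)$, given by the standard generators on the two factors of a fibre.

\begin{lem}
The structure $H(\E)=H^3(S,S_\Gamma)$ is an extension of $\Q(\eta_+-\eta_-)$, of type $(2,2)$, by $\Q\kappa$, of type $(0,0)$.
\end{lem}

\begin{proof}
Topologically $S_\Gamma=\wh A\times(\C^2\setminus0)\times\C^*$. Both $\eta_+$ and $\eta_-$ restrict to the generator coming from the middle factor. Also $H^2(S)=0$ and $H^1(\wh A)=0$, so $H^2(S_\Gamma)=H^2(\wh A)\cong\Q\kappa$. Now use the sequence of the pair.
\end{proof}

Define $\nu(\E)\in\R$ by $\delta_{H(\E)}(\eta_+-\eta_-)=\nu(\E)\,\kappa$.

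\begin{prop}\label{value}
There are $\theta\in G_{12}$ and $\gamma\in G_8$, with $\gamma\ne0$, such that $\delta_{X(\E)}(\theta)=\nu(\E)\,\gamma$ for every topologically trivial $\E$.
\end{prop}

\begin{proof}
Write $\wh X=\wh X(\E)$ and $D=\{e_0e_1e_2e_3=0\}\subset\wh X$. We have morphisms of pairs
$$r=(x,u,v_0)\colon(\wh X,D)\to(S,S_\Gamma),\qquad e\colon(\wh X,D)\to(\wh\PP,\wh A).$$
The group $H^*(\wh X,D)$ is a module over $H^*(\wh X\setminus D)$, compatibly with mixed Hodge structures. Hence $a\mapsto r^*a\cup e^*\Omega$ defines a morphism
$$H(\E)\to H^7(\wh X,D)\to V(X(\E))$$
of type $(4,4)$. Let $\gamma\in G_8$ and $\theta\in G_{12}$ be the images of $\kappa$ and $\eta_+-\eta_-$. Proposition \ref{diffeo} identifies the maps $r$ and $e$ topologically with those for $\OO^2$. So $\gamma$ and $\theta$ do not depend on $\E$. The formula now follows from the functoriality of $\delta$.

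It remains to show that $\gamma\ne0$. The two maps $\wh X\to\Delta^3$ induced by $x$ and by $e$ both send $\{e_j=0\}$ into the $j$-th facet. So they are linearly homotopic as maps of pairs, and $r^*\kappa=e^*\kappa$. By \eqref{top}, $\gamma$ is the pull-back under $e$ of a generator of $H^7(\wh\PP)$. This is nonzero because $e$ has a continuous section, by Lemma \ref{toric}.
\end{proof}

\begin{cor}\label{inv}
If $\E,\E'$ are topologically trivial and $X(\E)\sim X(\E')$, then $|\nu(\E)|=|\nu(\E')|$.
\end{cor}

\begin{proof}
The condition $h^{2,0}=0$ holds throughout the deformation class. Parallel transport along a chain of families gives an isomorphism of integral cohomology rings preserving $c_1$. By Lemma \ref{aut}, it respects the markings up to exchanging $\alpha$ and $\beta$. Pulling $\E'$ back by $w\mapsto-w$ leaves the variety $X(\E')$ unchanged, exchanges $\alpha$ and $\beta$, and changes the sign of $\nu(\E')$. So we may assume that the markings correspond. Now apply Propositions \ref{rigid} and \ref{value}.
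\end{proof}

\section{Fivefolds associated to three-manifolds}\label{s3}

We first express $\nu$ in terms of cycles. Let $C\subset\PP^3$ be a possibly reducible curve missing the six edges $H_i\cap H_j$. It meets $A$ in finitely many smooth points of $A$. Let $\wh C\subset\wh\PP$ be its cone, and put
$$U=\wh\PP\setminus\wh C,\qquad H_C=H^3(U,U\cap\wh A).$$

\begin{lem}\label{res}
The class $\kappa$ is nonzero in $H_C$. Taking residues along the components of $\wh C$ embeds $H_C/\Q\kappa$ into the space of $1$-cycles supported on $C$, regarded as a Hodge structure of type $(2,2)$.
\end{lem}

\begin{proof}
The cohomology of $\wh\PP$ with supports in $\wh C$ vanishes in degrees below $4$, and in degree $4$ it is the space of cycles. The cohomology of $\wh A$ with supports in $\wh C\cap\wh A$ also vanishes below degree $4$, as this set has codimension two in the smooth locus. So the cohomology of the pair $(\wh\PP,\wh A)$ with supports in $\wh C$ is zero in degree $3$, and in degree $4$ it embeds into the space of cycles. The localization sequence gives the claim.
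\end{proof}

For a cycle $z$ in the image, define $\nu(z)$ by $\delta_{H_C}(z)=\nu(z)\kappa$. This number is linear in $z$ and does not change when $C$ is enlarged. The squaring map $\psi(x)=(x_0^2,\dots,x_3^2)$ satisfies $\psi^*\kappa=\kappa$, so
\begin{equation}\label{psi}
\nu(\psi^*z)=\nu(z).
\end{equation}
Suppose that $\E$ is topologically trivial and that some twist $\E(-m)$ has a section $(s_+,s_-)$ whose zero cycles $z_\pm$ are supported on $C$. Then $x\mapsto(x,s_+(x),s_-(x))$ maps $(U,U\cap\wh A)$ to $(S,S_\Gamma)$, and the pull-back of $\eta_\pm$ has residue $z_\pm$. Therefore
\begin{equation}\label{zeros}
\nu(\E)=\nu(z_+-z_-).
\end{equation}

Now fix $T$ and $\rho\colon\pi_1(T)\to SL_2(k)$, and let $\VV$ be the associated flat bundle. Take the barycentric subdivision of a triangulation of $T$. Its vertices are coloured by $0,1,2,3$, and every tetrahedron $\Delta$ has one vertex of each colour. Put $\epsilon(\Delta)=+1$ if the order of the colours gives the orientation of $T$, and $\epsilon(\Delta)=-1$ otherwise. Adjacent tetrahedra have opposite signs. Consequently every simplex of dimension at most two lies in equally many tetrahedra of each sign.

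For a simplex $\sigma$, let $\VV_\sigma\cong\C^2$ be the space of flat sections over $\sigma$. Choose a $k$-rational vector $a_p\in\VV_p$ for every vertex $p$. If $\Delta$ has vertices $p_0,\dots,p_3$, numbered by colour, put
$$s_\Delta\colon\C^4\to\VV_\Delta,\quad x\mapsto\textstyle\sum_ix_ia_{p_i},\qquad L_\Delta=\PP(\ker s_\Delta)\subset\PP^3 .$$

\begin{lem}\label{lines}
For a general choice of the $a_p$, the $L_\Delta$ are lines missing the edges of $A$, and the lines of distinct tetrahedra of the same sign are disjoint. If $\Delta$ and $\Delta'$ share the triangle opposite to colour $j$, then $L_\Delta\cap H_j=L_{\Delta'}\cap H_j$.
\end{lem}

\begin{proof}
The last statement is clear from the definition. The first holds as soon as the vectors at the two ends of each edge of $T$ are independent.

Disjointness is a Zariski open condition, so it suffices to achieve it for one pair $\Delta,\Delta'$ at a time. Having the same sign, they differ at the vertices of at least two colours, say $0$ and $1$. Choose the vectors at these two vertices of $\Delta'$ to be zero, and those at its other two vertices to be independent. Then $L_{\Delta'}=\{x_2=x_3=0\}$. This line misses $L_\Delta$ if the vectors at the vertices of $\Delta$ of colours $0$ and $1$ are independent.
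\end{proof}

Put $z(T,\rho)=\sum_\Delta\epsilon(\Delta)L_\Delta$. To compute its invariant we use the Hodge-theoretic description of the volume. Let $R$ be the semi-simplicial variety which has, in degree $n$, one copy of $\VV_{\sigma_n}\setminus0$ for each flag $\sigma_0\subsetneq\dots\subsetneq\sigma_n$ of simplices of $T$. It is the complement of the zero section of $\VV$ over the nerve of $T$. Its Gysin sequence
$$0\to H^3(T)\to H^3(R)\to\Q\eta\to0$$
is an extension of type $(2,2)$ by type $(0,0)$. The real class of this extension is the Euler class of $\VV$ in absolute Hodge cohomology, that is, Beilinson's Chern class $c_2(\VV)\in H^3(T,\C/\R(2))$ \cite{beil}. Beilinson's class is a nonzero multiple of Borel's \cite{burgos}, which for $SL_2(\C)$ is a nonzero multiple of the volume class; see also \cite{gon}. Thus there is a universal constant $\lambda_0\ne0$ such that
\begin{equation}\label{reg}
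\langle\delta_{H^3(R)}(\eta),[T]\rangle=\lambda_0\vol(T,\rho).
\end{equation}

\begin{prop}\label{vol}
The number $\nu(z(T,\rho))$ is defined and equals $\lambda_0\vol(T,\rho)$.
\end{prop}

\begin{proof}
Let $C=\bigcup L_\Delta$. For a coloured simplex $\sigma$, let $U_\sigma\subset U$ be the locus where the coordinates of all colours absent from $\sigma$ vanish. For a coloured simplicial complex $T'$, let $N(T')$ be the semi-simplicial variety with one copy of $U_{\sigma_0}$ for each flag $\sigma_0\subsetneq\dots\subsetneq\sigma_n$ in $T'$. Its face maps are identities and inclusions.

The natural maps $N(\Delta^3)\to U$ and $N(\partial\Delta^3)\to U\cap\wh A$ are proper on geometric realizations. Their fibres are nerves of posets with a least element, hence contractible. So
$$H_C=H^3\bigl(N(\Delta^3),N(\partial\Delta^3)\bigr)$$
as mixed Hodge structures, and $\kappa$ is the pull-back of the generator of $H^3(\Delta^3,\partial\Delta^3)$.

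Choose compatible mixed Hodge complexes for the fifteen varieties $U_\sigma$, and let $\mathcal K(T')$ be the resulting total complex for $N(T')$. Each tetrahedron $\Delta$ of $T$ gives a restriction map $\mathcal K(T)\to\mathcal K(\Delta^3)$. Add these maps with the signs $\epsilon(\Delta)$. The contributions of every flag ending in a simplex of dimension at most two cancel. So the sum lands in the kernel of $\mathcal K(\Delta^3)\to\mathcal K(\partial\Delta^3)$. We obtain a morphism of mixed Hodge structures $H^3(N(T))\to H_C$.

The maps $s_\Delta$ have no zeros on $U$ and agree on common faces, so they define a morphism $N(T)\to R$. Consider the composite
$$H^3(R)\to H^3(N(T))\to H_C .$$
It sends $a\in H^3(T)$ to $\langle a,[T]\rangle\kappa$. It sends a lift of $\eta$ to a class whose restriction to $U$ is $\sum\epsilon(\Delta)s_\Delta^*\eta$, and whose residue is therefore $z(T,\rho)$. The claim follows from \eqref{reg} and the functoriality of $\delta$.
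\end{proof}

The degree of the curve $C$ grows with the size of the triangulation. The next step removes this degree from the topology.

\begin{prop}\label{bundle}
There is a bundle $\E'$ on $W$, defined over $k$, of rank two and with trivial determinant, such that $c_2(E'_\pm)=0$ and such that some twist $\E'(-m)$ has a section whose zero cycles $z_\pm$ miss the edges of $A$ and satisfy $z_+-z_-=2\,z(T,\rho)$.
\end{prop}

\begin{proof}
Place each line $L_\Delta$ in the component $W_{\epsilon(\Delta)}$. The two components receive the same number of lines. Add general lines of $\PP^3$, each placed in both components, until this number is $m^2/2$ for an even integer $m\ge2$. By Lemma \ref{lines}, the union $Z\subset W$ is a nodal curve with four nodes on each component.

The curve $Z$ is a local complete intersection in $W$. Indeed, in local coordinates $(s,t,f)$ centred at a node, the two lines have ideals $(s-fa_\pm,\,t-fb_\pm)$. These generators agree modulo $f$, so they glue to two functions on $W$. The scheme they define is Cohen--Macaulay and generically reduced, hence equal to $Z$. Let $I$ be the ideal of $Z$ and $\mathcal N=(I/I^2)^\vee$. On each line $\mathcal N$ restricts to $\OO(1)^2$.

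We double $Z$ following Ferrand. The line bundle $\LL=(\det\mathcal N)(2m)$ has degree $2m+2$ on each line. Its sections on a line take arbitrary values at the four nodes, so $H^1(Z,\LL)=0$. The bundle $\mathcal N\otimes\LL$ has a nowhere vanishing section: prescribe nonzero values at the nodes, and extend them by a general section of $\OO(2m+3)^2$ on each line. This section is a surjection $I\to\LL$. Its kernel $J$ is locally of the form $(a,b^2)$, where $I=(a,b)$. So $J$ defines a local complete intersection $Z'$, of multiplicity two along each line.

The exact sequence $0\to I^2/IJ\to J/IJ\to J/I^2\to0$ gives
$$\det(J/J^2)|_Z\cong\LL^2\otimes(\det\mathcal N^\vee\otimes\LL^{-1})\cong\OO_Z(2m).$$
As $H^1(Z,\LL)=0$, the map $\operatorname{Pic}Z'\to\operatorname{Pic}Z$ is injective. Hence $\det(J/J^2)\cong\OO_{Z'}(2m)$, which means that $\mathcal{E}xt^1(J,\OO(2m))\cong\OO_{Z'}$.

Serre's construction now applies on the Cohen--Macaulay threefold $W$. We have $\mathcal{H}om(J,\OO(2m))=\OO(2m)$, and $H^2(W,\OO(2m))=0$ because $\pi_*\OO_W=\OO\oplus\OO(-4)$. So a generator of the sheaf $\mathcal{E}xt^1$ comes from a global extension, which we twist to
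$$0\to\OO(m)\to\E'\to J(-m)\to0 .$$
Locally this is the Koszul resolution of $J$. Thus $\E'$ is locally free of rank two with trivial determinant, and $\E'(-m)$ has a section with zero scheme $Z'$. On each component
$$c_2(E'_\pm)+m^2=c_2(E'_\pm(-m))=2\cdot m^2/2,$$
so $c_2(E'_\pm)=0$. The added lines cancel in $z_+-z_-$. All choices can be made over the infinite field $k$.
\end{proof}

The squaring map lifts to $W$ by $\psi(x,w)=(\psi(x),wf)$. The lift preserves both components.

\begin{lem}\label{trivial}
The bundle $\E=(\psi\circ\psi)^*\E'$ is topologically trivial.
\end{lem}

\begin{proof}
Since $W\setminus W_-=(\C^*)^3$, we have, with any coefficients,
$$H^i(W)=H^i(\PP^3)\oplus H^i_c((\C^*)^3).$$
The obstructions to trivializing an $SL_2(\C)$-bundle on $W$ lie in the groups $H^{i+1}(W,\pi_i(S^3))$, that is, in $H^4(W,\Z)$, $H^5(W,\Z/2)$ and $H^6(W,\Z/2)$.

The first obstruction is $c_2(\E')$. As $c_2(E'_-)=0$, it lies in $H^4_c((\C^*)^3,\Z)$, which is torsion free of type $(1,1)$. But the second Chern class of an algebraic bundle lies in $F^2$, so it vanishes.

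The map $\psi^*$ multiplies $H^i_c((\C^*)^3)$ by $2^{i-3}$ and $H^6(\PP^3)$ by $8$. So it is zero on $H^5(W,\Z/2)$ and on $H^6(W,\Z/2)$. One pull-back makes the bundle trivial on the $5$-skeleton, and a second makes it trivial on $W$.
\end{proof}

\begin{df}
We write $X(T,\rho)$ for any fivefold $X(\E)$ with $\E$ obtained in this way.
\end{df}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{B}]
The variety $X(T,\rho)$ is smooth, projective, rational and defined over $k$. It is diffeomorphic to $M$ by Lemma \ref{trivial} and Proposition \ref{diffeo}. Once the triangulation is fixed, the construction is algebraic, and $\tau$ carries a set of choices for $\rho$ to a set of choices for $\tau\rho$. This proves (1).

Pull back the section of Proposition \ref{bundle} by $\psi\circ\psi$. Then \eqref{zeros}, \eqref{psi} and Proposition \ref{vol} give
$$\nu(\E)=2\,\nu(z(T,\rho))=2\lambda_0\vol(T,\rho).$$
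So (2) follows from Corollary \ref{inv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\tau_1,\dots,\tau_r\colon K\to\C$ represent the complex places of $K$. By Borel's theorem \cite{borel}, the regulators at these places map $K_3(K)$ onto a lattice in $\R^r$. The map from $H_3(SL_2(K),\Z)$ to the indecomposable quotient of $K_3(K)$ is surjective \cite{ht}, and the decomposable part is finite. Every homology class of degree three is represented by a closed connected oriented $3$-manifold. Hence the vectors $(\vol(T,\tau_i\rho))_i$, with $\rho$ defined over $K$, form a lattice in $\R^r$.

Choose $(T,\rho)$ such that the numbers $|\vol(T,\tau_i\rho)|$ are nonzero and pairwise distinct, and put $X=X(T,\rho)$. Assertion (1) follows from Theorem \ref{B} and from Proposition \ref{diffeo}, applied to the finitely many conjugates of $X$.

If $\sigma$ is the identity on $K$, then $X^\sigma=X$. Conversely, suppose that $X^\sigma\sim X$ although $\iota'=\sigma|_K$ differs from the inclusion $\iota$ of $K$. For every $\tau\in\Gal$ we have $X^{\tau\sigma}\sim X^\tau$, and so
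$$|\vol(T,\tau\iota'\rho)|=|\vol(T,\tau\iota\rho)| .$$
Complex conjugation $c$ changes the sign of the volume, which therefore vanishes at real embeddings. By our choice of $\rho$, the embeddings $\tau\iota$ and $\tau\iota'$ are either both real or complex conjugate to each other. In other words, every element $\tau^{-1}c\tau$ preserves the set $\{\iota,\iota'\}$.

These elements topologically generate $\mathrm{Gal}(\bar\Q/\Q^{\mathrm{tr}})$, where $\Q^{\mathrm{tr}}$ is the field of totally real numbers. The orbit of $\iota$ under this group has $[K:K\cap\Q^{\mathrm{tr}}]\ge3$ elements. This contradiction proves (2).

Finally, any $\sigma\ne1$ moves some $a\in\bar\Q$. The field $K=\Q(a,\sqrt[3]2)$ satisfies the hypothesis, because $x^3-2$ is irreducible over $\Q^{\mathrm{tr}}$. So the action is faithful.
\end{proof}

\begin{oss}
If $\vol(T,\rho)\ne0$, then $X(T,\rho)$ is diffeomorphic to a toric variety but is not deformation equivalent to any. Indeed, for a toric variety $X$, squaring the Cox coordinates acts on $\Gr^W_{2p}H^*(\wh X)$ by $2^p$. This splits $V(X)$, so $\delta_X=0$.
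\end{oss}

\section{Two examples}

\begin{ex}
Let $T$ be the Weeks manifold and let $\rho$ be a lift of its holonomy to $SL_2(\bar\Q)$. Its volume is $0.9427\ldots$, and its trace field is the cubic field of discriminant $-23$ \cite{mr}. Let $\sigma$ map this field into $\R$. Then $\sigma\rho$ is conjugate to its complex conjugate, so its volume is zero. Hence $X(T,\rho)$ and $X(T,\rho)^\sigma$ are symplectomorphic for a suitable polarization, but they are not deformation equivalent.
\end{ex}

\begin{ex}
Let $K=\Q(z)$ with $z^4-z+1=0$. This field has two complex places and no proper subfield other than $\Q$. Since $1-z=-z^4$, the symbol $[z]$ lies in the rational Bloch group of $K$. By the comparison of this group with $K_3(K)$ (see \cite{ny}), there is a pair $(T,\rho)$ over $K$ whose volumes at the embeddings $\tau$ are a fixed nonzero multiple of $D(\tau z)$, where $D$ is the Bloch--Wigner dilogarithm. At the two roots in the upper half plane,
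$$D(0.7271+0.4300\,i)\approx0.846,\qquad D(-0.7271+0.9341\,i)\approx0.595 .$$
By the proof of Theorem \ref{A}, the four conjugates of $X(T,\rho)$ lie in four different deformation classes on $M$.
\end{ex}

\end{document}
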